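\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}\newcommand{\fC}{\mathfrak C}\newcommand{\fF}{\mathfrak F}
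\newcommand{\fP}{\mathfrak P}\newcommand{\fQ}{\mathfrak Q}\newcommand{\fS}{\mathfrak S}
\newcommand{\LL}{\mathfrak L}\newcommand{\fg}{\mathfrak g}
\newcommand{\BA}{\mathbb A}\newcommand{\BH}{\mathbb H}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}\newcommand{\ft}{{}^{\tau}}\newcommand{\wt}{\widetilde}
\newcommand{\cHom}{\mathcal Hom}

\title[Higher theta series for arbitrary dual pairs]{Higher theta series for arbitrary dual pairs\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng, Yun and Zhang defined higher theta series, valued in Chow groups of moduli of Hermitian shtukas, by a Fourier expansion that depends on a Lagrangian sub-bundle. Their modularity conjecture, now a theorem, says that the sum is independent of this choice. We attach to every family of symplectic shtukas of even length an explicit cycle class on a double cover of the base. Its definition involves no Lagrangian, and we prove that it equals the Fourier series attached to any Lagrangian subshtuka. This gives automorphic higher theta kernels for all reductive dual pairs, including unitary groups of odd rank and anisotropic groups, for which there is no Fourier series to write down. It also gives a new proof of the modularity conjecture.
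\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theta function is usually presented as a sum over a lattice, and its modularity says that the sum does not depend on the polarization used to write it. Weil's construction \cite{Weil} needs no such presentation. Over a function field, the value of his theta function at a symplectic bundle $\cH$ is, up to a metaplectic sign, a Gauss sum raised to the power $h^0(\cH)$. It can therefore be restricted to any reductive dual pair. Kudla's arithmetic theta series \cite{Kud04}, by contrast, are defined only as generating series of special cycles, so they live only on groups with a Siegel parabolic subgroup.

The same is true of the \emph{higher} theta series on moduli of shtukas, introduced by Feng, Yun and Zhang in \cite{FYZ}. In this paper we find the closed formula of which their series is the Fourier expansion.

\subsection{The modularity conjecture}\label{ss:conj}

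Let $X$ be a smooth, projective, geometrically connected curve over $k=\mathbf F_q$, with $q$ odd, and let $\nu\colon X'\to X$ be a connected \'etale double cover with quadratic character $\eta$. Fix a line bundle $\LL$ on $X$, a nontrivial character $\psi_0$ of $k$, and a character $\mu$ of $\mathrm{Pic}(X')$ restricting to $\eta^n$ on $\mathrm{Pic}(X)$. Let $\cG$ be a $\nu^*\LL$-valued skew-Hermitian bundle of rank $2m$ on $X'$, and $\cE\subset\cG$ a Lagrangian sub-bundle with extension class $e_{\cG,\cE}$. Up to a constant factor, the higher theta series of \cite{FYZ} is
\begin{equation}\label{eq:FYZ}
\wt Z^r_m(\cG,\cE)=\mu(\det\cE)\,q^{n\deg\cE/2}\sum_a\psi_0(\langle e_{\cG,\cE},a\rangle)\,\zeta_*[\cZ^r_\cE(a)]\ \in\ \Ch^{mr}(\Sht^r_{U(n),\LL}).
\end{equation}
Conjecture 4.15 of \cite{FYZ} asserts that this class is independent of $\cE$.

The conjecture was proved in \cite{FYZ} for $n=m=1$, and for $m=1$ after intersecting with CM cycles. On the generic fiber it was proved in $\ell$-adic cohomology by Feng--Yun--Zhang \cite{FYZI} and in Chow groups by Feng--Khan \cite{FK}. Feng--Yun--Zhang \cite{FYZIII} have recently proved it in full, together with a refinement for general linear groups. These works compare the Fourier series attached to two Lagrangians. They do not produce a class when no Lagrangian exists, for instance when $\cG$ has odd rank.

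\subsection{Main results}

By a \emph{shtuka} $\cM$ over an algebraic stack $S$ we mean vector bundles $\cM_0,\dots,\cM_r=\ft\cM_0$ on $X\times S$, together with sub-bundles $\cM_i^\flat\subset\cM_{i-1}\oplus\cM_i$ whose two projections are isomorphisms at the generic point of every fiber. Here $\tau$ is pullback by the Frobenius of $S$. The points where a projection is not an isomorphism are the \emph{legs}. The \emph{length} of $\cM$ is the total fiberwise length of the sheaves $\cM_i/\cM_i^\flat$. The compatible systems of sections $t_i$ of $\cM_i$ with $t_r=\ft t_0$ form a derived special cycle $\zeta\colon Z(\cM)\to S$, whose virtual codimension is the length.

A shtuka $\cH$ is \emph{symplectic} if the $\cH_i$ carry perfect alternating $\omega_X$-valued forms, compatible with $\cH_r=\ft\cH_0$, and each $\cH_i^\flat$ is Lagrangian for the difference of the two forms. A \emph{Lagrangian subshtuka} is a termwise exact sequence of shtukas $0\to\cL\to\cH\to\cH/\cL\to0$ in which each $\cL_i$ is Lagrangian. Its connecting map $\partial$ gives a $k$-valued function $Q(t)=\frac12\langle\partial t_0,t_0\rangle$ on $Z(\cH/\cL)$, and we put
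\[
\vartheta(\cH,\cL)=\zeta_*\big(\psi_0(Q)\cdot[Z(\cH/\cL)]\big).
\]
The sum in \eqref{eq:FYZ} is the case $\cH=\nu_*\cHom(\cG,\cF)$, with $\cF$ the universal Hermitian shtuka.

\subsubsection{The theta cycle}
Put $\fg=\sum_{x\in k}\psi_0(x^2/2)$. For a double cover $\wt S\to S$, let $\Ch^d(\wt S)^-$ be the subspace on which the deck transformation acts by $-1$.

\begin{thm}\label{th:main}
To every symplectic shtuka $\cH$ of length $2d>0$ over any base $S$ one can attach an \'etale double cover $\wt S\to S$ and a class $\Theta(\cH)\in\Ch^d(\wt S)^-$, compatibly with isomorphisms and base change, so that the following hold.
\begin{enumerate}
\item Every Lagrangian subshtuka $\cL$ determines a section $o_\cL\colon S\to\wt S$, and
\[
o_\cL^*\,\Theta(\cH)=\fg^{-\chi(\cH_0/\cL_0)}\,\vartheta(\cH,\cL),
\]
where $\chi$ is the fiberwise Euler characteristic.
\item The double cover for $\cH\oplus\cH'$ is the product of those for $\cH$ and $\cH'$ as $\{\pm1\}$-torsors, and $\Theta(\cH\oplus\cH')=\Theta(\cH)\cdot\Theta(\cH')$.
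\item If $\overline\cH$ denotes $\cH$ with the opposite form, then $\Theta(\cH)\cdot\Theta(\overline\cH)=\zeta_*[Z(\cH)]$, the cover being trivialized by the diagonal Lagrangian.
\end{enumerate}
\end{thm}

The class is given by a formula with two terms. Suppose that $\cH$ has $2d$ steps of length one; the general case reduces to this on a flag bundle. Let $Y_j$, for $j=0,1$, be the locus where $h^0(\cH_i)=1$ for $i\equiv j\pmod 2$ and $h^0(\cH_i)=0$ for the other $i$. In a universal family, $Y_j$ has codimension $d$ and its preimage in the double cover has two components $Y_j^\pm$. Then $\Theta(\cH)$ is the pullback of
\begin{equation}\label{eq:formula}
\Theta=(-2)^{-d}\,(y_1+\overline{\fg}\,y_0),\qquad y_j=[\overline{Y_j^+}]-[\overline{Y_j^-}].
\end{equation}

\subsubsection{Arbitrary dual pairs}
Let $F=k(X)$, with ad\`ele ring $\BA$. Let $A$ be a finite-dimensional $F$-algebra with an $F$-linear involution, and $H$ its unitary group. Suppose that an $\cO_X$-order of $A$ acts on $\cH$, the involution being the adjoint. Each $g\in H(\BA)$ then transforms $\cH$ into another symplectic shtuka $g\cH$.

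\begin{thm}\label{th:pairs}
Let $\cH$ have length $2d>0$. Suppose that $S$ is smooth and connected, and has a geometric point whose legs lie over the generic point of $X$. Let $\wt H(\BA)$ be the metaplectic double cover of $H(\BA)$. It splits canonically over $H(F)$, and each $\wt g\in\wt H(\BA)$ identifies the double covers of $S$ attached to $\cH$ and $g\cH$. For a compact open subgroup $K_H$, the rule $\wt g\mapsto\Theta(g\cH)$ defines a genuine function
\[
H(F)\backslash\wt H(\BA)/K_H\longrightarrow\Ch^d(\wt S)^-.
\]
\end{thm}

This applies to every reductive dual pair $(G,H)$, of type I or II, with $S$ a component of a moduli stack of $G$-shtukas (Example \ref{ex:pairs}). There is no condition on the Witt index of $H$. For example, when $r$ is even, a skew-Hermitian bundle of \emph{odd} rank $m'$ gives a class of codimension $m'r/2$ on a double cover of $\Sht^r_{U(n),\LL}$. For $m'=n$ odd these are theta cycles of middle dimension, which the series \eqref{eq:FYZ} never reach. In Theorem \ref{th:main}, both members of the pair may even have legs.

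\subsubsection{The case of a Siegel parabolic}
By Theorem \ref{th:main}(1), the normalized series of any two Lagrangian subshtukas agree up to the sign $o_{\cL_1}/o_{\cL_2}$. We compute this sign in Proposition \ref{pr:change}, and obtain a new proof of the modularity theorem of \cite{FYZIII} as Corollary \ref{co:FYZ}.

\subsection{Some remarks on the method}

Everything depends only on the perfect complexes $R\Gamma(X,\cH_i)$ and the correspondences between them. We therefore forget the curve and work on the smooth stacks classifying such linear algebra data, whose Chow groups in codimension $d$ are small. On the stack of symplectic data, the anti-invariant classes form a plane spanned by $y_0$ and $y_1$. On the stack of data with a Lagrangian, every class is a combination of special cycles and of classes that do not involve the quadratic form. Anti-invariance eliminates the latter, and two examples determine the remaining coefficients. We use no sheaf-theoretic Fourier transform or categorical trace.

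The derived description of special cycles is that of \cite{FYZ}. The shape of \eqref{eq:formula} was suggested by Lysenko's theta sheaf \cite{Lys}, whose two summands belong to the loci $h^0=0$ and $h^0=1$. On the locus $h^0(\cH_0)=0$, the class $\Theta$ is the square root Euler class of Edidin and Graham \cite{EG}. We use Ranicki's algebraic surgery \cite{Ran} throughout. The passage to transverse Lagrangians and Gauss sums in \S\ref{ss:FYZ} follows \cite{FYZI}.

We note what is not done here. The kernels in Theorem \ref{th:pairs} correspond to the vectors of the Weil representation fixed by self-dual lattices; we do not construct a linear map on the whole representation. For non-minuscule modifications we work with exact relative positions, not with their closures. For odd length there is no universal class of this kind (Remark \ref{rm:odd}).

\subsection{Notation}

Stacks are derived, possibly higher, Artin stacks locally of finite type over $k$; the bases of shtukas are classical. Fibers, cones and fiber products are derived. Finiteness and topological notions refer to classical truncations. For a perfect complex $E$, we write $E^*$ for its dual and $\Tot(E)$ for its stack of sections, which is smooth over the base if $E$ has amplitude $\le0$. We put
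\[
\Ch^j(S)=H^{2j}_{\mathrm{mot}}(S,\mathbf Q(j))\otimes\mathbf C .
\]
For smooth $S$ this is the Chow group used in \cite{FYZ}. The characteristic of $k$ is $p$, and $\epsilon$ is the quadratic character of $k^\times$.

\part{Construction of the theta cycle}

\section{Special cycles attached to spans}

In this section we isolate the linear algebra on which a special cycle depends.

\subsection{Summary of intersection theory}
We use the theory of Khan \cite[\S\S2--3, Appendix A]{Khan}, reviewed in \cite[\S6.1]{FYZ}, through the following facts.

\begin{enumerate}
\item[(I1)] Let $Z\to S$ be finite and quasi-smooth of virtual codimension $d$, and $f$ a locally constant function on $Z$ with finitely many values. Pushing forward $f$ times the fundamental class gives $\int_Zf\in\Ch^d(S)$. This class commutes with base change and is multiplicative in fiber products. If $Z\to S$ is an isomorphism on classical truncations, with tangent complex $N[-1]$ for a vector bundle $N$, then $\int_Z1=c_d(N)$.
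\item[(I2)] Homotopy invariance and the projective bundle formula hold. Let $Y$ be closed in a smooth stack $S$. If $Y$ is smooth of codimension $c$, then $\Ch^{j-c}(Y)\to\Ch^j(S)\to\Ch^j(S-Y)$ is exact and the self-intersection formula holds. If $Y$ has codimension $\ge j$ and finitely many components of codimension $j$, then their classes span the kernel of $\Ch^j(S)\to\Ch^j(S-Y)$.
\item[(I3)] Let $f$ be a smooth morphism whose geometric fibers have the rational motive of a point. Then $f^*$ is an isomorphism on $\Ch^*$. Indeed, the map $f_\sharp\mathbf Q\to\mathbf Q$ commutes with base change, and a rational motive that vanishes at all geometric points is zero \cite[Proposition 3.24]{Ayoub}.
\end{enumerate}

For a correspondence $p_0,p_1\colon\fC\to\fB$, let $\Fix(\fC)$ classify the points $x$ of $\fC$ together with an isomorphism $p_1(x)\cong\mathrm{Frob}(p_0(x))$.

\begin{lemma}\label{le:fix}
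If $p_1$ is smooth, then $\Fix(\fC)$ is smooth. Suppose moreover that $\fC'\rightrightarrows\fB'$ is a locally closed subcorrespondence with $p_1\colon\fC'\to\fB'$ smooth. Then $\Fix(\fC')$ is smooth and locally closed in $\Fix(\fC)$, and its normal bundle is the pullback of the normal bundle of $\fC'$ in $p_1^{-1}(\fB')$.
\end{lemma}

\begin{proof}
The differential of Frobenius is canonically zero. So the tangent complex of $\Fix(\fC)$ is the pullback of the relative tangent complex of $p_1$, functorially in the correspondence.
\end{proof}

\subsection{Spans}

\begin{defn}
A \emph{span} over $S$ is a diagram of perfect complexes
\[
M=\big(M_0\xleftarrow{\ a\ }M^\flat\xrightarrow{\ b\ }\ft M_0\big).
\]
Put $N(M)=\cone(b)$, $N'(M)=\cone(a)$ and $\chi(M)=\operatorname{rank}M_0$. We call $M$ \emph{good of length $d$} if $M_0$ has amplitude $[0,1]$ and $N(M)$, $N'(M)$ are vector bundles of rank $d$. Then $M^\flat$ also has amplitude $[0,1]$, and $a$, $b$ are injective on $H^0$ at every point.
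\end{defn}

Spans form a stable $\infty$-category. Let $\one=(\cO=\cO=\ft\cO)$. If $M^\sharp$ is the pushout of $a$ and $b$, then $M^*=(M_0^*\leftarrow M^{\sharp*}\to\ft M_0^*)$ defines a duality on this category. Put $M^\vee=M^*[-1]$. If $M$ is good then so is $M^\vee$, with
\[
N(M^\vee)=N'(M)^*,\qquad N'(M^\vee)=N(M)^*.
\]

The \emph{special cycle} $Z(M)$ is the stack of maps $\one\to M$. Equivalently, it is the zero fiber of
\[
\Tot(M^\flat)\to\Tot(\ft M_0),\qquad v\mapsto bv-\ft(av).
\]

\begin{lemma}\label{le:finite}
If $M$ is good of length $d$, then $Z(M)\to S$ is finite, unramified, and quasi-smooth of virtual codimension $d$, with tangent complex $N(M)[-1]$.
\end{lemma}

\begin{proof}
The differential of the defining map is $b$, which gives the tangent complex. The classical truncation is affine over $S$, with coordinate ring generated by the coherent sheaf $H^0(M^{\flat*})$. Locally each section of this sheaf has the form $a^*\lambda$, because $N'(M)$ is a vector bundle. On $Z(M)$ we have $(a^*\lambda)^q=b^*(\ft\lambda)$. Thus the $q$-th power of each generator is linear in the generators, and the coordinate ring is finite.
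\end{proof}

\subsection{Quadratic spans}
A \emph{symmetric form} on $M$ is a symmetric form $B$ on $M_0$ with a homotopy $a^*B\simeq b^*(\ft B)$. It is the same as a symmetric map $M\to M^*$. A good span with a symmetric form, possibly degenerate, will be called \emph{quadratic}. The function $Q(v)=\frac12B(av,av)$ on $Z(M)$ satisfies $Q^q=Q$, so it is locally constant with values in $k$. For $t\in k$ put
\[
\vartheta_t(M)=\int_{Z(M)}\psi_0(tQ)\in\Ch^d(S),\qquad\vartheta(M)=\vartheta_1(M).
\]
These classes are multiplicative in orthogonal sums. Scaling $v$ shows that $\vartheta_{c^2t}=\vartheta_t$ for $c\in k^\times$. Let $\langle c\rangle$ be $\one$ with the form $cxy$. Then
\begin{equation}\label{eq:stab}
\vartheta_t(M\oplus\langle c\rangle)=\epsilon(ct)\,\fg\,\vartheta_t(M)\qquad(c,t\in k^\times).
\end{equation}

From now on $d\ge1$.

\begin{example}\label{ex:test}
Let $\ell_1,\dots,\ell_d$ be the universal line bundles on $B\Gm^d$, and put $e=\prod_ic_1(\ell_i)\ne0$. Give the zero form to the good spans
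\[
A_1=\bigoplus_{i=1}^{d}\big(0\leftarrow\ell_i[-1]\to0\big),\qquad
A_0=\bigoplus_{i=1}^{d-1}\big(0\leftarrow\ell_i[-1]\to0\big)\oplus\big(\ell_d\leftarrow0\to\ft\ell_d\big).
\]
Their special cycles consist of the zero section alone. By (I1),
\begin{equation}\label{eq:test}
\chi(A_1)=0,\quad\vartheta_t(A_1)=e,\qquad\chi(A_0)=1,\quad\vartheta_t(A_0)=qe.
\end{equation}
\end{example}

\section{Symplectic spans}

\subsection{Algebraic surgery}
A \emph{symplectic complex} is a perfect complex $K$ with a nondegenerate form $\wedge^2K\to\cO[-1]$. A \emph{cobordism} from $K'$ to $K$ is a Lagrangian correspondence. That is, it is a diagram $K'\leftarrow K^\flat\to K$ with a homotopy between the two pulled back forms, such that $K^\flat\to K'\oplus K\to K^{\flat*}[-1]$ is a fiber sequence. A Lagrangian in $K'$ is a cobordism from $K'$ to $0$. Cobordisms compose by fiber product.

These notions make sense in any stable $\infty$-category with duality in which $2$ is invertible, in particular for spans. So do the following facts of algebraic surgery; see \cite{Ran} and \cite[\S2.4]{CDH}.

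\begin{enumerate}
\item[(S1)] A cobordism to $K$ is equivalent to an \emph{isotropic map} $T[-1]\to K$, meaning a map with a null-homotopy of the pulled back form. One has
\[
K^\flat=\fib(K\to T^*),\qquad K'=\cone(T[-1]\to K^\flat).
\]
For $K=0$ the null-homotopy is a symmetric form on $T$, and $K'=\Crit(T):=\fib(T\to T^*)$. Thus a Lagrangian $L\to K'$ is equivalent to a presentation $K'=\Crit(M)$, where $M=\cone(L\to K')$.
\item[(S2)] A factorization of this cobordism into two is equivalent to a map $T_1\to T$. The intermediate object is obtained from the isotropic map $T_1[-1]\to K$.
\item[(S3)] A symplectic object $K$ with two Lagrangians $L_1,L_2$ is equivalent to a nondegenerate symmetric object $V$ with a map $M_1\to V$. Here $V=\cone(L_1\oplus L_2\to K)$ and $M_j=\cone(L_j\to K)$. The form on $M_1$ is pulled back from $V$. The object $M_2$ is $\fib(V\to M_1^*)$, with the negative of the pulled back form.
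\end{enumerate}
To deduce (S2) from (S1), let $T_2=\cone(T_1\to T)$ and filter $\Sym^2T$ with graded pieces $\Sym^2T_1$, $T_1\otimes T_2$, $\Sym^2T_2$. This shows that extending an isotropic map from $T_1$ to $T$ amounts to giving an isotropic map from $T_2[-1]$ to the intermediate object. Statement (S3) is (S2) for cobordisms from $0$ to $0$; reversing such a cobordism negates the form on $V$.

Concretely, a \emph{symplectic span} $K$ is a cobordism from a symplectic complex $K_0$ to $\ft K_0$. Its datum in (S1) is $T=N'(K)\cong N(K)^*$. If $M$ is quadratic of length $d$, the triangle
\begin{equation}\label{eq:crit}
M^\vee\to\Crit(M)\to M
\end{equation}
shows that $\Crit(M)$ is a good symplectic span of length $2d$. Since $\Crit(\langle c\rangle)=0$ for $c\neq0$, we have $\Crit(M\oplus\langle c\rangle)=\Crit(M)$.

\subsection{Orientations}
For any span $M$, computing $\det M^\flat$ in two ways gives an isomorphism
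\[
\delta_M\colon(\det M_0)^{\otimes(q-1)}\cong\det N(M)\otimes\det N'(M)^{-1}.
\]
Let $K$ be a good symplectic span of length $2d$. Then $\delta_K$ trivializes the square of the line bundle
\[
\lambda(K)=\det N(K)\otimes(\det K_0)^{\otimes(1-q)/2}.
\]
When $K_0=0$, the span is a nondegenerate quadratic bundle $T$, and this trivialization is its determinant, up to a sign depending only on $d$. We multiply the trivialization, for all $K$, by the sign that makes it the signed discriminant $(-1)^d\det$ in this case.

\begin{defn}
An \emph{orientation} of $K$ is a section of $\lambda(K)$ with square $1$. Orientations form an \'etale double cover $\wt S\to S$.
\end{defn}

With our normalization, hyperbolic quadratic bundles are orientable. In particular $\Crit(A_1)$ is orientable.

For $K=\Crit(M)$, the triangle \eqref{eq:crit} gives
\[
\det K_0=(\det M_0)^{\otimes2},\qquad\det N(K)=\det N(M)\otimes\det N'(M)^{-1}.
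\]
So $\delta_M$ is a trivialization of $\lambda(K)$, which we call $o(M)$.

\begin{lemma}\label{le:or}
After rescaling by constants that depend only on $\chi(M)$ and $d$, the section $o(M)$ is an orientation of $\Crit(M)$, and
\begin{equation}\label{eq:flip}
o(M\oplus\langle c\rangle)=\epsilon(c)\,o(M)\qquad(c\in k^\times).
\end{equation}
There are natural isomorphisms $\lambda(K)\otimes\lambda(K')\cong\lambda(K\oplus K')$, compatible with squares, which take $o(M)\otimes o(M')$ to $o(M\oplus M')$.
\end{lemma}

\begin{proof}
Determinants are compatible with triangles and duality up to signs that depend only on ranks. The isomorphism $\delta_K$ is the product of $\delta_M$ and $\delta_{M^\vee}$, and duality identifies the second factor with the first. So $o(M)^2$ is such a sign.

Adding $\langle c\rangle$ does not change $\delta_M$, up to such a sign. It multiplies the identification $\det K_0=(\det M_0)^{\otimes2}$ by $\pm c^{\pm1}$, which is the determinant of the acyclic complex $[\cO\xrightarrow{c}\cO]$. It therefore multiplies $o(M)$ by $\pm c^{(q-1)/2}$, with a sign depending only on $\chi(M)$ and $d$. We remove these signs by rescaling, starting from $\chi=0$ and proceeding in both directions. Now \eqref{eq:flip} holds, so $o(M)^2$ depends only on $d$. It is a square in $k$ because $\Crit(A_1)$ is orientable, and one more rescaling makes it $1$.

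Under the standard isomorphism $\lambda(K)\otimes\lambda(K')\cong\lambda(K\oplus K')$, the ratio of $o(M)\otimes o(M')$ to $o(M\oplus M')$ is a constant depending only on ranks. By \eqref{eq:flip} it depends only on the two lengths, and we absorb it into the isomorphism. The result respects squares up to a constant depending on the lengths. This constant is $1$, since a product of orientations goes to an orientation in the cases just considered.
\end{proof}

\section{The theta cycle}

In this section we compute the anti-invariant classes of codimension at most $d$ on the stack of symplectic spans, and define $\Theta$.

\subsection{A stratification}
Let $\fB$ be the stack of symplectic complexes of amplitude $[0,1]$. It is an Artin stack, because the stack of perfect complexes of this amplitude is one \cite{TV}. At a point of $\fB$ put $h(K)=\dim H^0(K)=\dim H^1(K)$. Let $\fB_h$ be the locally closed substack where $H^1(K)$ is locally free of rank $h$.

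Let $\fS$ be the stack of good symplectic spans of length $2d$. For a vector bundle $T$, the isotropic maps $T[-1]\to K$ form a $\Sym^2T^*$-torsor over $\Tot(T^*\otimes K[1])$. So the stack of pairs consisting of a bundle and an isotropic map is smooth over $\fB$. By (S1) and Lemma \ref{le:fix}, $\fS$ is smooth.

Let $\fF\to\fS$ be the bundle of complete flags in $T$. By (S2), it classifies sequences
\[
K_0,\ K_1,\ \dots,\ K_{2d}=\ft K_0
\]
joined by \emph{elementary} cobordisms, those whose datum $T$ is a line bundle. For $\mathbf h=(h_0,\dots,h_{2d})$ with $h_0=h_{2d}$, let $\fF_{\mathbf h}$ be the reduced locally closed substack where $h(K_i)=h_i$. A tilde denotes the double cover of orientations.

\begin{lemma}\label{le:strata}
Suppose that $\fF_{\mathbf h}$ is nonempty.
\begin{enumerate}
\item We have $|h_i-h_{i-1}|\le1$ for all $i$, and $\fF_{\mathbf h}$ is smooth of codimension $\sum_{i\,:\,h_{i-1}\ge h_i}h_{i-1}$.
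\item If $h_{i-1}=h_i$ for some $i$, then $\Ch^*(\wt\fF_{\mathbf h})^-=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider elementary cobordisms from $K'$ to $K$, with $K$ in $\fB_h$. The isotropic map induces $\xi\colon T\to H^1(K)$, and the morphism recording $(K,T,\xi)$ is smooth. Where $\xi\ne0$, the complex $K'$ lies in $\fB_{h-1}$.

The locus $\xi=0$ has codimension $h$. On it, the null-homotopies of $T[-1]\to K$ form a torsor under the vector bundle $T^{-1}\otimes H^0(K)$. The choice of one splits the cobordism as the sum of the identity of $K$ and a cobordism to $0$. The latter is given by an arbitrary form $\beta\in T^{-2}$, and
\[
K'=K\oplus[T\xrightarrow{\ \beta\ }T^{-1}].
\]
So $K'$ lies in $\fB_h$ where $\beta\neq0$, and in $\fB_{h+1}$ on the divisor $\beta=0$.

We have found three strata, each smooth over $\fB_h$. On them $h(K')$ equals $h-1$, $h$, $h+1$, and their codimensions are $0$, $h$, $h+1$. Iterating from $K_{2d}$ down to $K_0$ and applying Lemma \ref{le:fix} gives (1).

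(2) Let $f\colon U\to\fF_{\mathbf h}$ be the affine bundle of null-homotopies at the $i$-th step. Over $U$ that step has a direct summand $0\leftarrow T[-1]\to0$. Acting by $-1$ on this summand, and by the identity on everything else, defines an automorphism of the morphism $f$. It is trivial on $K_0$ and acts by $-1$ on $\det N(K)$, so it exchanges the two orientations. Hence $\wt f\colon\wt U\to\wt\fF_{\mathbf h}$ is isomorphic to its composite with the deck transformation, and $\wt f^*$ kills anti-invariant classes. But $\wt f^*$ is injective by homotopy invariance.
\end{proof}

\subsection{The two alternating strata}
If no two consecutive $h_i$ are equal, then $h_{i-1}=h_i+1$ for exactly $d$ values of $i$. The codimension is then at least $d$. Equality holds only for the strata
\[
Y_1=\fF_{(0,1,0,\dots,1,0)},\qquad Y_0=\fF_{(1,0,1,\dots,0,1)}.
\]
By semicontinuity, neither meets the closure of the other. By the proof of Lemma \ref{le:strata}, the normal bundle of $Y_j$ is an iterated extension of the lines $H^0(K_i)^{\otimes-2}$, for $0\le i<2d$ with $h_i=1$.

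Over an algebraically closed field, a symplectic complex with $h=1$ has the form $\ell\oplus\ell^{-1}[-1]$, and its automorphisms are the scalings of the line $\ell$. By (S1), an elementary cobordism between it and $0$ is given by a line with the zero form, so these scalings lift uniquely to it. Hence $Y_j$ has a single geometric point, with connected automorphism group $\Gm^d$.

For $\Crit(A_j)=A_j\oplus A_j^\vee$, the bundle $T=N'(A_j)\oplus N(A_j)^*$ is a sum of lines. Order them as
\[
\ell_1,\ell_1^{-1},\dots,\ell_d,\ell_d^{-1}\quad(j=1),\qquad
\ft\ell_d^{-1},\ell_1,\ell_1^{-1},\dots,\ell_{d-1},\ell_{d-1}^{-1},\ell_d\quad(j=0).
\]
The resulting flag defines a map $B\Gm^d\to Y_j$, under which the nonzero $H^0(K_i)$ with $i<2d$ are $\ell_1,\dots,\ell_d$. The orientation $o(A_j)$ lifts it to a map $\alpha_j\colon B\Gm^d\to\wt Y_j$. The cover $\wt Y_j\to Y_j$ is geometrically split and has a $k$-point, so it is split. Let $Y_j^+$ be the component containing the image of $\alpha_j$, and $Y_j^-$ the other one. Put $y_j=[\overline{Y_j^+}]-[\overline{Y_j^-}]$. The self-intersection formula gives
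\begin{equation}\label{eq:restr}
\alpha_j^*y_j=(-2)^de,\qquad\alpha_j^*y_{1-j}=0.
\end{equation}

\begin{prop}\label{pr:plane}
We have $\Ch^j(\wt\fF)^-=0$ for $j<d$, and $y_0,y_1$ form a basis of $\Ch^d(\wt\fF)^-$. Pullback identifies $\Ch^d(\wt\fS)^-$ with $\Ch^d(\wt\fF)^-$.
\end{prop}

\begin{proof}
The codimension of $\fF_{\mathbf h}$ is at least $\max_ih_i$. So we may discard the closed substack where some $h_i>d$. The finitely many remaining strata can be added one at a time, in order of increasing $\sum h_i$. By (I2) and Lemma \ref{le:strata}, no stratum contributes to $\Ch^j(\wt\fF)^-$ for $j<d$. For $j=d$ only $Y_0$ and $Y_1$ contribute, each by at most one dimension. The classes $y_0,y_1$ are independent by \eqref{eq:restr}.

Finally, $\Ch^*(\wt\fF)$ is a free $\Ch^*(\wt\fS)$-module on monomials in the Chern classes of the flag, and these are invariant. Since there are no anti-invariant classes of codimension less than $d$, those of codimension $d$ come from $\wt\fS$.
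\end{proof}

\begin{defn}
The \emph{theta cycle} is $\Theta=(-2)^{-d}(y_1+\overline\fg\,y_0)\in\Ch^d(\wt\fS)^-$. For a good symplectic span $K$ of length $2d$ over $S$, let $\Theta(K)\in\Ch^d(\wt S)^-$ be its pullback.
\end{defn}

Since $\fg\overline\fg=q$, equations \eqref{eq:test} and \eqref{eq:restr} show that $\Theta$ is the unique anti-invariant class with
\begin{equation}\label{eq:norm}
\alpha_j^*\Theta=\fg^{-\chi(A_j)}\vartheta(A_j)\qquad(j=0,1).
\end{equation}

\begin{remark}\label{rm:odd}
The locus $K_0=0$ in $\wt\fS$ is $B\mathrm{SO}(2d)$, and $\alpha_1$ is induced by its maximal torus. So $\Theta$ restricts there to the class of \cite{EG}. If the length is odd, every $\mathbf h$ has two equal consecutive entries, and the proof above shows that all anti-invariant Chow groups of the universal stack vanish.
\end{remark}

\part{Properties of the theta cycle}

\section{The Fourier expansion}

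The goal of this section is to show that \eqref{eq:norm} holds for every quadratic span.

\begin{thm}\label{th:fourier}
For every quadratic span $M$ of length $d$ over any base,
\[
o(M)^*\,\Theta(\Crit M)=\fg^{-\chi(M)}\,\vartheta(M).
\]
\end{thm}

Let $\fP_\chi$ be the stack of good spans of length $d$ with $\chi(M)=\chi$. Let $\fQ_\chi$ be the corresponding stack of quadratic spans, and $\pi\colon\fQ_\chi\to\fP_\chi$ the map forgetting the form.

\subsection{The stack of good spans}
By Lemma \ref{le:finite}, the zero section of a special cycle is open and closed. Let $Z_\chi^*$ be its complement in the universal special cycle over $\fP_\chi$.

\begin{lemma}\label{le:P}
\begin{enumerate}
\item The stack $\fP_\chi$ is smooth. It is irreducible if $\chi\ge d$.
\item The stack $Z^*_\chi$ is smooth, and its image in $\fP_\chi$ is closed of codimension $d$. It is irreducible if $\chi>d$. At the geometric points $(M,v)$ of a dense open substack, $Z(M)$ consists of the $k$-multiples of $v$.
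\end{enumerate}
\end{lemma}

\begin{proof}
(1) A diagram $M_0\leftarrow M^\flat\to M_1$ whose cones are vector bundles is built from $M_1$ in two steps. One chooses $N$ with a map $M_1\to N$, and then $N'$ with a map $N'\to M^\flat[1]$. Both maps are sections of complexes of amplitude $[-1,0]$. So Lemma \ref{le:fix} gives smoothness.

Over the locus where $H^1(M_1)$ is locally free of rank $h$, fix the ranks of $H^0(M_1)\to N$ and of $N'\to H^1(M^\flat)$. This defines strata that are smooth over that locus and on which $H^1(M_0)$ is locally free. They have positive codimension unless both ranks are maximal. If $\chi\geq d$ and both are maximal, then the first map is surjective and $\dim H^1(M_0)=\max(h-d,0)$. At a point of $\fP_\chi$ this dimension equals $h$, which forces $h=0$. By Lemma \ref{le:fix}, the locus where $M_0$ and $M^\flat$ are vector bundles is therefore dense in $\fP_\chi$. It is open in a vector bundle over $B\mathrm{GL}_\chi\times B\mathrm{GL}_{\chi-d}$, hence irreducible.

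(2) A nonzero map $v\colon\one\to M$ is injective on $H^0$ in all three terms, so its cone $M'$ is good. Thus $Z_\chi^*$ is the stack of maps $M'\to\one[1]$ over $\fP_{\chi-1}$. This is the zero fiber of
\[
\Tot(M_0'^*[1])\to\Tot(M'^{\flat*}[1]),\qquad x\mapsto a^*x-b^*(\ft x).
\]
Its relative tangent complex is $N'(M')^*[1]$, so it is smooth over $\fP_{\chi-1}$. Each geometric fiber is an image of $\Tot(M'^{\flat*})$, so it is irreducible. With (1), this proves smoothness and irreducibility.

As $Z_\chi^*$ is smooth, its virtual codimension $d$ is its actual codimension, and it is finite over $\fP_\chi$. The same statement for $\chi-1$ shows that $Z(M')$ has no nonzero points over a dense open substack of $\fP_{\chi-1}$. The last assertion holds on its preimage.
\end{proof}

\subsection{Forms on a given span}
We treat linear forms, meaning maps $M\to\one$, together with symmetric forms, as they are needed in \S\ref{ss:change}. Write $n=1$ or $n=2$ for the degree of the form.

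\begin{lemma}\label{le:forms}
The stack of forms of degree $n$ on a good span $M$ is smooth over the base. Over an algebraically closed field $\kappa$, it is the product of a smooth subgroup $G$ of a vector group with a connected stack having the motive of a point. The identity component of $G$ is an affine space, and consists of the forms that vanish on $Z(M)(\kappa)$.
\end{lemma}

\begin{proof}
The stack is the zero fiber of
\[
\phi\colon\Tot(\Sym^nM_0^*)\to\Tot(\Sym^nM^{\flat*}),\qquad B\mapsto a^*B-b^*(\ft B).
\]
Its tangent complex is the fiber of $a^*$. This is $N'^*$ for $n=1$, and is filtered by $\Sym^2N'^*$ and $N'^*\otimes M^{\flat*}$ for $n=2$. It has amplitude $\le0$, which proves smoothness.

Over $\kappa$ the span splits as $H^0(M)\oplus H^1(M)[-1]$. So $\phi$ is a product of maps $W_0\to W_0'$, $BW_1\to BW_1'$ and $B^2W_2\to B^2W_2'$ induced by homomorphisms of vector groups. The fibers of the last two are $[W_1'/W_1]$ and $B[W_2'/W_2]$, which are connected and have the motive of a point. Let $G$ be the kernel of the first, the smooth surjection
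\[
\phi_0\colon\Sym^nE_0^*\to\Sym^nE^{\flat*},\qquad E=H^0(M).
\]
Its identity component $G^\circ$ is a smooth connected unipotent group over $\kappa$, hence an affine space. Forms in $G^\circ$ vanish on $Z(M)(\kappa)$, since their values there lie in $k$.

For the converse, consider a character $G\to\mathbf Z/p$. By pushout it gives an extension of $\Sym^nE^{\flat*}$ by $\mathbf Z/p$. Every such extension has the form $y^p-y=\lambda$ for a linear form $\lambda\in\Sym^nE^\flat$ \cite[\S8.3]{Serre}. So the character is the restriction of an additive function $y$ on $\Sym^nE_0^*$ with
\[
y^p-y=\lambda\circ\phi_0=\langle a\lambda,B\rangle-\langle\lambda',B\rangle^q,\qquad\text{where }\ft\lambda'=b\lambda .
\]
Modulo functions of the form $y^p-y$, the right side is the linear function $\langle a\lambda-\lambda',B\rangle$. It must therefore vanish. Thus $b\lambda=\ft(a\lambda)$, and the character is $B\mapsto-\mathrm{Tr}_{k/\mathbf F_p}\langle a\lambda,B\rangle$.

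Let $E'\subset E^\flat$ be the smallest subspace with $\lambda\in\Sym^nE'$. As $a$ and $b$ are injective, $bE'=\ft(aE')$. By Lang's theorem, $E'$ is spanned by elements of $Z(M)(\kappa)$. So a form vanishing on $Z(M)(\kappa)$ is killed by every character $G\to\mathbf Z/p$. Since $G/G^\circ$ is an elementary abelian $p$-group, such a form lies in $G^\circ$.
\end{proof}

\begin{prop}\label{pr:span}
If $\chi>d$, then $\Ch^d(\fQ_\chi)$ is spanned by $\pi^*\Ch^d(\fP_\chi)$ and the classes $\vartheta_t$ for $t\in k$.
\end{prop}

\begin{proof}
Let $\fP^\circ$ be the complement of the image of $Z_\chi^*$. By Lemma \ref{le:forms} and (I3), the map $\Ch^d(\fP^\circ)\to\Ch^d(\pi^{-1}\fP^\circ)$ is an isomorphism. Classes of codimension $d$ extend from $\fP^\circ$ to $\fP_\chi$, since the complement has codimension $d$ (the next term of the localization sequence vanishes). By (I2), $\Ch^d(\fQ_\chi)$ is therefore spanned by $\pi^*\Ch^d(\fP_\chi)$ and the components of the image of $Z_\chi^*\times_{\fP_\chi}\fQ_\chi$.

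This last stack is the disjoint union of the loci $Z^*(c)$ where $Q(v)=c$, for $c\in k$. Each is smooth over the irreducible stack $Z_\chi^*$. By Lemmas \ref{le:P}(2) and \ref{le:forms}, its geometric fibers over a dense open substack are connected or empty. So $Z^*(c)$ is irreducible or empty, and in the first case $\int_{Z^*(c)}1$ is a nonzero multiple of the class of its image. The zero section contributes $c_d(N)$, which comes from $\fP_\chi$. Modulo this class, Fourier inversion on $k$ expresses each $\int_{Z^*(c)}1$ in terms of the $\vartheta_t$.
\end{proof}

\subsection{Proof of Theorem \ref{th:fourier}}
It suffices to treat the universal span on $\fQ_\chi$. Let $\Theta_\chi\in\Ch^d(\fQ_\chi)$ be the left side of the identity. For $c\in k^\times$, let $j_c\colon\fQ_\chi\to\fQ_{\chi+1}$ be the map adding $\langle c\rangle$. It does not change $\Crit(M)$. Since $\Theta$ is anti-invariant, \eqref{eq:flip} gives
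\begin{equation}\label{eq:anti}
j_c^*\Theta_{\chi+1}=\epsilon(c)\,\Theta_\chi .
\end{equation}
By \eqref{eq:stab} and \eqref{eq:anti} with $c=1$, the identity for $\chi+1$ implies the identity for $\chi$. So we may assume $\chi\ge d$.

By Proposition \ref{pr:span}, we can write
\[
\Theta_{\chi+1}=\pi^*x+\sum_{t\in k}a_t\vartheta_t .
\]
Fix a nonsquare $w\in k^\times$ and apply $j_1^*-j_w^*$. The left side becomes $2\Theta_\chi$. The two maps have the same effect on the underlying span, so $\pi^*x$ and $\vartheta_0$ are killed. For $t\neq0$, the class $\vartheta_t$ becomes $2\epsilon(t)\fg\,\vartheta_t$ by \eqref{eq:stab}. Hence there are constants $u,u'\in\mathbf C$ with
\[
\Theta_\chi=u\,\vartheta_1+u'\,\vartheta_w\quad\text{in }\Ch^d(\fQ_\chi).
\]
Pull this back to the families $A_1\oplus\langle1\rangle^{\chi}$ and $A_0\oplus\langle1\rangle^{\chi-1}$. By \eqref{eq:stab}, \eqref{eq:test}, \eqref{eq:norm} and \eqref{eq:anti}, we get
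\[
e=\fg^\chi\big(u+(-1)^\chi u'\big)e,\qquad
\fg^{-1}qe=\fg^{\chi-1}\big(u-(-1)^\chi u'\big)qe .
\]
As $e\ne0$, it follows that $u'=0$ and $u=\fg^{-\chi}$. \qed

\section{Products and change of Lagrangian}

\subsection{Products}

\begin{prop}\label{pr:prod}
Let $K$ and $K'$ be good symplectic spans of lengths $2d,2d'>0$. With orientations multiplied as in Lemma \ref{le:or},
\[
\Theta(K\oplus K')=\Theta(K)\cdot\Theta(K').
\]
If $\overline K$ is $K$ with the opposite form, then $\Theta(K)\cdot\Theta(\overline K)=\int_{Z(K)}1$, for the orientation given by the diagonal.
\end{prop}

\begin{proof}
We may work on the product $\wt\fF\times\wt\fF'$ of the two universal stacks. Both sides of the first identity are anti-invariant under each of the two deck transformations. Stratify by products of strata. The proof of Lemma \ref{le:strata}(2) shows that a stratum carries no such class if either factor has two equal consecutive entries. As in Proposition \ref{pr:plane}, the classes of this kind in codimension $d+d'$ are then spanned by the four products $y_i\times y_j'$. By \eqref{eq:restr}, they are detected by the four maps $\alpha_i\times\alpha_j'$. There the identity follows from Theorem \ref{th:fourier}, because $\vartheta$ is multiplicative.

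The diagonal of $K\oplus\overline K$ is Lagrangian, and the antidiagonal is a Lagrangian complement. So $K\oplus\overline K=\Crit(K)$ for the zero form on $K$. As $\chi(K)=0$, the second identity follows from the first and Theorem \ref{th:fourier}.
\end{proof}

\subsection{Change of Lagrangian}\label{ss:change}
Let $L_1,L_2$ be good Lagrangians in a good symplectic span of length $2d$ over a connected base $S$, and let $M_1,M_2,V$ be as in (S3). Suppose that at some geometric point $s$ the span $V_s$ consists of vector spaces in degree $0$ and isomorphisms. By Lang's theorem, $V_s=V_k\otimes\one$ for a nondegenerate quadratic space $(V_k,Q)$ over $k$. It has dimension $\chi(M_1)+\chi(M_2)$. Put
\[
\gamma(V_k)=|V_k|^{-1/2}\sum_{x\in V_k}\psi_0(Q(x)).
\]

\begin{prop}\label{pr:change}
In $\Ch^d(S)$ we have
\[
q^{-\chi(M_1)/2}\,\vartheta(M_1)=(-1)^d\,\gamma(V_k)\,q^{-\chi(M_2)/2}\,\vartheta(M_2).
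\]
\end{prop}

\begin{proof}
By Theorem \ref{th:fourier}, $\vartheta(M_1)=c\,\vartheta(M_2)$, where
\[
c=\fg^{\chi(M_1)-\chi(M_2)}\cdot o(M_1)/o(M_2).
\]
This number is constant in connected families. We must show that $c=(-1)^dq^{-\chi(M_2)}\sum_x\psi_0(Q(x))$. Adding $\langle1\rangle$ to both $M_1$ and $V$ leaves $M_2$ unchanged and multiplies both sides by $\fg$. So we may assume $\chi:=\chi(M_1)\ge d$.

By (S3), the data at $s$ define a point of the stack $\mathfrak R$ of good spans $M$ in $\fP_\chi$ with a map $M\to V_k\otimes\one$. By Lemma \ref{le:forms} with $n=1$, the stack $\mathfrak R$ is smooth over $\fP_\chi$, with connected fibers where $Z(M)$ has no nonzero points. By Lemma \ref{le:P}, $\mathfrak R$ is connected. So we may compute $c$ on the family $M_1=A_1\oplus\one^{\chi}$, with the zero map to $V_k\otimes\one$.

There $M_2=M_1^\vee\oplus(V_k\otimes\one)$, with the form $0\oplus(-Q)$. Hence
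\[
\vartheta(M_1)=q^\chi e,\qquad\vartheta(M_2)=(-1)^de\sum_x\psi_0(-Q(x)).
\]
The product of the two Gauss sums is $q^{\chi(M_1)+\chi(M_2)}$, which gives the required value of $c$.
\end{proof}

\part{Applications}

\section{Higher theta series}

\subsection{Proof of Theorem \ref{th:main}}
For a shtuka $\cM$, let $R\Gamma(\cM)$ be the span with $M_0=R\Gamma(X,\cM_0)$ and
\[
M^\flat=R\Gamma(X,\cM_1^\flat)\times_{R\Gamma(X,\cM_1)}\cdots\times_{R\Gamma(X,\cM_{r-1})}R\Gamma(X,\cM_r^\flat).
\]
The sheaves $\cM_i/\cM_i^\flat$ and $\cM_{i-1}/\cM_i^\flat$ are flat over $S$ with finite support. So $R\Gamma(\cM)$ is good, of the same length as $\cM$. Its special cycle is $Z(\cM)$. This construction is exact and commutes with base change.

If $\cH$ is symplectic, then by Serre duality each $R\Gamma(X,\cH_i)$ is a symplectic complex and each $R\Gamma(X,\cH_i^\flat)$ is a cobordism. Their composite $R\Gamma(\cH)$ is a good symplectic span. We let $\wt S$ be its cover of orientations, and put $\Theta(\cH)=\Theta(R\Gamma(\cH))$.

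For a Lagrangian subshtuka, the form identifies $\cH/\cL$ with the Serre dual of $\cL$. So $R\Gamma(\cL)$ is a Lagrangian in $R\Gamma(\cH)$. By (S1), $R\Gamma(\cH)=\Crit(M)$ with $M=R\Gamma(\cH/\cL)$, and the form $M\to M^*$ is the connecting map. Put $o_\cL=o(M)$. Part (1) is now Theorem \ref{th:fourier}, and parts (2) and (3) are Proposition \ref{pr:prod}. \qed

\subsection{Proof of Theorem \ref{th:pairs}}
We first define $g\cH$. For almost all places $v$, the element $g_v$ is a unit of the completed order, and near these places we keep $\cH$. At each remaining place, choose $a_v\in A^\times$ close to $g_v$, and replace $\cH$ by $a_v\cH$ over a neighborhood of $v$. The form on $a_v\cH$ is perfect there, because $a_v^*a_v$ is close to $1$. The result is a symplectic shtuka of the same length, independent of the choices.

Let $s$ be the given geometric point. For each $v$, the Frobenius-invariant sections of $\cH_s$ on the formal neighborhood of $v$ form a self-dual lattice $\BH_v$ in a symplectic $F_v$-space, on which $H(F_v)$ acts. Put $\BH=\prod_v\BH_v$. The lattice attached to $g\cH$ is $g\BH$. For a lattice $\BH'$ of finite index in both, consider the $k$-line
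\[
\det(g\BH:\BH)=\det\nolimits_k(g\BH/\BH')\otimes\det\nolimits_k(\BH/\BH')^{-1}.
\]
It has degree zero as a graded line, since both lattices are self-dual. Let $\wt H(\BA)$ be the group of pairs $(g,x)$, where $x$ is a generator of this line modulo $k^{\times2}$, with product
\[
(g,x)(g',x')=(gg',\,g(x')\otimes x).
\]
This is the restriction of the metaplectic cover, in its description by determinant lines; cf.\ \cite{Lys}. It splits over the stabilizer $K_H$ of the order's completion, that is, the group of units of the completed order lying in $H(\BA)$.

Let $S'\subset S$ be the open substack where the legs avoid the finitely many places at which $\cH$ was altered. It contains $s$. Over $S'$ the shtukas $\cH$ and $g\cH$ agree near the legs. So their spans have the same bundles $N$ and $N'$, with the same pairing. The determinants of $R\Gamma(X,g\cH_0)$ and $R\Gamma(X,\cH_0)$ differ by a line bundle with a Frobenius structure, through which the two isomorphisms $\delta$ correspond. Its Frobenius invariants form a local system of $k$-lines with stalk $\det(g\BH:\BH)$. Hence $x^{(q-1)/2}$ identifies the orientations of $\cH$ and $g\cH$ at $s$.

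An element of $\pi_1(S',s)$ preserves $\BH_v$ and commutes with $g_v$ at each altered place. Modulo squares, it acts on $\det(g\BH:\BH)$ by the product of the metaplectic commutators with the $g_v$. These are trivial, since commuting elements of a symplectic group over a local field have commuting metaplectic lifts \cite[Chapitre 2, II.5]{MVW}. So the identification extends over $S'$. As $S$ is smooth and $S'$ is dense, it extends to an isomorphism $\iota_{\wt g}$ of double covers of $S$. Define
\[
\theta(\wt g)=\iota_{\wt g}^*\,\Theta(g\cH).
\]
This function is right $K_H$-invariant. It is genuine because $\Theta$ is anti-invariant.

An element $\gamma\in H(F)$ gives isomorphisms $g\cH\cong\gamma g\cH$, and hence maps $\gamma_*$ on orientations. Let $\wt\gamma$ be the unique lift of $\gamma$ with $\iota_{\wt\gamma}=\gamma_*$. The formula for the product and transport of structure give
\[
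\iota_{\wt\gamma\wt g}=\gamma_*\circ\iota_{\wt g}.
\]
Therefore $\gamma\mapsto\wt\gamma$ is a homomorphism. Since $\Theta$ is compatible with isomorphisms, $\theta(\wt\gamma\wt g)=\theta(\wt g)$. \qed

\begin{example}\label{ex:pairs}
Let $(G,H)$ be a reductive dual pair in the symplectic group of an $F$-vector space $W$, and let $A$ be the commutant of $G$ in $\mathrm{End}(W)$. Choose a self-dual $\omega_X$-valued lattice in $W$, and a smooth model of $G$ over $X$ that preserves it. Consider $G$-shtukas with prescribed relative positions and any level structure, whose legs avoid the level and the places where the model is not reductive. Their moduli stack is smooth over the space of legs. The associated bundles form a symplectic shtuka, since each modification is locally given by a cocharacter, and an order of $A$ acts on it. Theorem \ref{th:pairs} applies to every component on which the length is even and positive. Whenever $g\cH$ has a Lagrangian subshtuka, Theorem \ref{th:main}(1) expands $\theta(\wt g)$ in special cycles.
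\end{example}

\subsection{Hermitian shtukas}\label{ss:FYZ}
We return to the notation of \S\ref{ss:conj}, with $r>0$. Let $\cF$ be the universal shtuka on $\Sht^r_{U(n),\LL}$, and let $\cG$ be a $\nu^*\LL$-valued skew-Hermitian bundle of any rank $m'$. The trace of the product of the two forms makes $\cH_\cG=\nu_*\cHom(\cG,\cF)$ a symplectic shtuka of length $m'r$.

For any bundle $\cE$ on $X'$, the stack $Z(\nu_*\cHom(\cE,\cF))$ is the derived special cycle of \cite[\S5]{FYZ}. By \cite[Theorem 6.6]{FYZ}, its fundamental class is $\sum_a[\cZ_\cE^r(a)]$. So if $m'r$ is even, Theorem \ref{th:main}(3) reads
\[
\Theta(\cH_\cG)\cdot\Theta(\overline\cH_\cG)=\sum_a\zeta_*[\cZ^r_\cG(a)].
\]
For $n=m'=1$, the degree of the right side is computed in \cite[\S10]{FYZ} as an $r$-th central derivative of an Eisenstein series. This derivative is thus an intersection number of two theta cycles of middle dimension.

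\begin{cor}[{first proved in \cite{FYZIII}}]\label{co:FYZ}
For $\cG$ of rank $2m$, the class $\wt Z_m^r(\cG,\cE)$ is independent of $\cE$.
\end{cor}

\begin{proof}
A Lagrangian $\cE$ gives the Lagrangian subshtuka $\cL=\nu_*\cHom(\cG/\cE,\cF)$ of $\cH_\cG$. Its quotient $\nu_*\cHom(\cE,\cF)$ has length $mr$ and Euler characteristic $\chi=n(m\deg\LL-\deg\cE)$. On $\cZ^r_\cE(a)$ the function $Q$ equals $\langle e_{\cG,\cE},a\rangle$, once the symplectic form is scaled by a suitable element of $k^\times$ independent of $\cE$. So, up to a factor independent of $\cE$,
\[
\wt Z^r_m(\cG,\cE)=\mu(\det\cE)\,q^{-\chi/2}\,\vartheta(\cH_\cG,\cL).
\]

Any two Lagrangians of the generic fiber of $\cG$ are transverse to a third. So it suffices to compare $\cE_1$ and $\cE_2$ that are generically transverse. The torsion sheaf $\cG/(\cE_1\oplus\cE_2)$ then has divisor $\nu^*D$ for a divisor $D$ on $X$. Let $\sigma$ be the involution of $X'$. Taking determinants in $\cE_2\to\cG/\cE_1=\sigma^*\cE_1^*\otimes\nu^*\LL$ gives
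\[
\det\cE_2\otimes\nu^*\cO(D)\cong\sigma^*(\det\cE_1)^{-1}\otimes\nu^*\LL^{m}.
\]
Since $\mu\circ\sigma^*=\mu^{-1}$, it follows that
\[
\mu(\det\cE_2)=\mu(\det\cE_1)\,\eta(D)^n\,\eta(\LL)^{mn}.
\]
Moreover $\eta(\LL)^{n}=(-1)^r$ whenever the stack of shtukas is nonempty \cite[Lemma 2.10]{FYZ}.

The stack is smooth over $X'^r$, so each connected component has a geometric point whose legs avoid $D$. Proposition \ref{pr:change} applies there, and it remains to check that $\gamma(V_k)=\eta(D)^n$.

The space $V_k$ is a torsion $\cO_{X'}$-module with divisor $n\nu^*D$, and the adjoint of a function $f$ for its form is $\sigma(f)$. The number $\gamma$ is a product over the places of $X$. It does not change when we pass to $I^\perp/I$ for an isotropic submodule $I$. At a split place this reduces the module to zero. At an inert place it reduces the module to one of length $0$ or $1$, according to the parity of the original length. In length $1$ the form is the trace of a multiple of the norm form of the residue extension, and its normalized Gauss sum is $-1$. Hence $\gamma(V_k)=\eta(D)^n$.
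\end{proof}

\end{document}
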